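\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\mcg}{\operatorname{MCG}}
\newcommand{\Bg}{\operatorname{Big}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\hp}{\hat\pi}
\newcommand{\hd}{\hat d}

\title{Extensions of Hierarchically Quasiconvex Subgroups\\ are Hierarchically Hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
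\noindent Let $S$ be a closed orientable surface of genus at least 2. We show that every hierarchically quasiconvex subgroup of $\mcg(S)$ has a hierarchically hyperbolic $\pi_1(S)$-extension. This contains Russell's theorem on multicurve stabilizers, and it answers a question of Dowdall, Durham, Leininger, Russell, and Sisto on reducibly geometrically finite groups. We also give parabolically geometrically finite groups whose extensions are not hierarchically hyperbolic, disproving a conjecture of Dowdall, Durham, Leininger, and Sisto.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed orientable surface of genus at least 2 and let $z\in S$. Forgetting the point $z$ gives the Birman exact sequence
\[1\to\pi_1(S)\to\mcg(S;z)\to\mcg(S)\to1.\]
The preimage $E_G$ of a subgroup $G<\mcg(S)$ is the \emph{$\pi_1(S)$-extension} of $G$. These groups are the fundamental groups of surface bundles with injective monodromy, and one would like to read the geometry of $E_G$ from the way $G$ sits in $\mcg(S)$.

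The model result is due to Farb and Mosher \cite{FM} and Hamenst\"adt \cite{Ham}: $E_G$ is Gromov hyperbolic exactly when $G$ is convex cocompact. When $G$ contains reducible elements of infinite order, the natural substitute is the hierarchical hyperbolicity of Behrstock, Hagen, and Sisto \cite{BHS2}. It holds for $G=\mcg(S)$, and Russell proved it when $G$ is the stabilizer of a multicurve \cite{Rus}. It also holds for lattice Veech groups \cite{DDLS}, for finitely generated Veech groups \cite{Bon}, and, by recent work of Dowdall, Durham, Leininger, Russell, and Sisto, for parabolically geometrically finite groups with cyclic peripheral subgroups \cite{DDLRS}.

Convex cocompact subgroups, multicurve stabilizers, and $\mcg(S)$ itself are all \emph{hierarchically quasiconvex}: their subsurface projections are quasiconvex, and these projections determine the subgroup up to bounded distance (Definition \ref{def:hqc}). We prove that this property alone is enough.

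\begin{thm}\label{thm:main}
Let $S$ be a closed orientable surface of genus at least 2. If $G<\mcg(S)$ is hierarchically quasiconvex, then $E_G$ is a hierarchically hyperbolic group.
\end{thm}

The general theory \cite{BHS2,HHP} then gives the following.

\begin{cor}
If $G<\mcg(S)$ is hierarchically quasiconvex, then $E_G$ has at most quadratic Dehn function, is semihyperbolic, has solvable conjugacy problem, and has finitely many conjugacy classes of finite subgroups.
\end{cor}

The group $E_G$ is usually distorted in $\mcg(S;z)$, so it does not inherit a structure from the larger group. Russell's proof builds a quasi-tree and applies a combinatorial criterion. In our setting the hyperbolic spaces need not be quasi-trees, and we verify the axioms directly.

Several of our tools are borrowed. The description of curves on the marked surface by regions of the hyperbolic plane, and the resulting sections, come from \cite{KLS,LMS}. Ladders and their retractions come from \cite{Mit,Ham,MS}. The graph of surviving curves was studied in \cite{GLP}. The closest predecessor of Section \ref{sec:hyp} is \cite[Theorem 1.4]{DDLRS}, where the hyperbolicity of the curve graph of the marked surface is used to prove that a tree bundle over a parabolically geometrically finite group is hyperbolic.

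\subsection{Geometric finiteness in $\mcg(S)$}

A finitely generated subgroup $G<\mcg(S)$ is \emph{reducibly geometrically finite} (RGF) if it is hyperbolic relative to finitely many reducible subgroups and its coned-off Cayley graph equivariantly quasi-isometrically embeds in the curve graph \cite{ABDHMW}. It is \emph{parabolically geometrically finite} (PGF) if, in addition, each peripheral subgroup is virtually an abelian group of multitwists \cite{DDLS}. Questions 1.8 and 1.9 of \cite{DDLRS} ask which peripheral subgroups make the extension of an RGF group hierarchically hyperbolic, and whether full multicurve stabilizers do. We give a sufficient condition for the first and a positive answer to the second.

\begin{thm}\label{thm:rgf}
Let $G$ be an RGF group whose peripheral subgroups are hierarchically quasiconvex. Then $G$ is hierarchically quasiconvex, so $E_G$ is a hierarchically hyperbolic group. This applies when each peripheral subgroup is a multicurve stabilizer or is virtually generated by powers of Dehn twists about disjoint curves, with no restriction on the rank.
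\end{thm}

It was conjectured in \cite[Conjecture 1.11]{DDLS}, and asked again in \cite[Question 1.5]{DDLRS}, that every PGF group has a hierarchically hyperbolic extension. This is false. Write $\mathsf T_c$ for the Dehn twist about $c$.

\begin{thm}\label{thm:counter}
Let $c_1,c_2,c_3$ be distinct curves bounding a pair of pants in $S$, and let
\[A=\{\mathsf T_{c_1}^{n_1}\mathsf T_{c_2}^{n_2}\mathsf T_{c_3}^{n_3}: n_1+n_2+n_3=0\}\cong\ZZ^2.\]
Suppose that $A\le G<\mcg(S)$ and that every finite index subgroup of $A$ has finite index in its centralizer in $G$. Then $E_G$ is not a hierarchically hyperbolic group. This applies to $G=A$ and to every PGF group having $A$ as a peripheral subgroup.
\end{thm}

Non-elementary examples are given by Loa's free products \cite{Loa}. Since $A$ is undistorted, Theorem \ref{thm:counter} also shows that Theorem \ref{thm:main} fails for general undistorted subgroups. On the other hand, hierarchical quasiconvexity is not necessary. A multitwist with two or more components does not generate a hierarchically quasiconvex subgroup, so Theorem \ref{thm:main} does not recover all of the cyclic peripheral case in \cite{DDLRS}.

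\subsection{Outline of the paper}

Section \ref{sec:back} fixes notation and Section \ref{sec:sketch} sketches the argument. Section \ref{sec:cells} relates subsurface projections on the marked surface to convex sets in the hyperbolic plane. In Section \ref{sec:domains} we define the structure on $E_G$, in Section \ref{sec:hyp} we show that its spaces are hyperbolic, and in Section \ref{sec:axioms} we check the axioms. Theorems \ref{thm:rgf} and \ref{thm:counter} are proved in Section \ref{sec:apps}.

\section{Background and notation}\label{sec:back}

\subsection{Coarse geometry}

A quantity is \emph{bounded} if it has a bound depending only on $S$, $G$, and constants already fixed. The letter $C$ denotes such a bound. Two sets are \emph{near} each other if the distance between them is bounded, and $A\approx A'$ means that $A\cup A'$ has bounded diameter. \emph{Large} and \emph{far} mean beyond a suitable bounded threshold.

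We use the standard properties of the closest point projection $\pp$ to a quasiconvex subset of a hyperbolic space. It is coarsely Lipschitz. A geodesic from $x$ to the subset passes near $\pp x$. The image of $[x,y]$ lies near $[\pp x,\pp y]$, and if $\pp x$ is far from $\pp y$ then $[\pp x,\pp y]$ lies near $[x,y]$.

\begin{prop}[{\cite[Proposition 3.1]{Bow}}]\label{prop:guess}
Suppose each pair of vertices $x,y$ of a connected graph lies in a uniformly coarsely connected set $L(x,y)$. Assume that $L(x,y)$ is uniformly bounded when $x,y$ are equal or adjacent, and that $L(x,y)$ lies in a uniform neighborhood of $L(x,v)\cup L(v,y)$ for every $v$. Then the graph is hyperbolic and $L(x,y)$ is Hausdorff close to each geodesic from $x$ to $y$, with constants depending only on these bounds.
\end{prop}

\subsection{Surfaces and subsurface projection}

Let $S^z$ be $S$ with $z$ marked. Subsurfaces are connected, essential, and taken up to isotopy; annuli and pairs of pants are allowed. We write $V\nest U$ if $V=U$, or if $V$ lies in $U$ and is not a peripheral annulus of $U$. We write $V\pnest U$ if also $V\ne U$. We write $V\perp U$ if $V$ and $U$ are distinct and can be made disjoint. Subsurfaces that are neither nested nor disjoint \emph{overlap}. A curve \emph{cuts} $U$ if it cannot be isotoped off $U$.

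The curve graph $\C(U)$ is hyperbolic \cite{MM1}. Let $\pi_U$ be the subsurface projection and let $d_U(a,b)$ be the diameter of $\pi_U(a)\cup\pi_U(b)$. For a pair of pants we set $d_U=0$. Fix a pair of curves $\mu$ that fills $S$, and put $\pi_U(\phi)=\pi_U(\phi\mu)$ for $\phi\in\mcg(S)$. We say $\phi$ is \emph{between} $\phi_1$ and $\phi_2$ if $\pi_U(\phi)$ is near $[\pi_U\phi_1,\pi_U\phi_2]$ for every $U$. The following facts hold on any surface of finite type.

\begin{thm}\label{thm:MM}
\begin{enumerate}
\item\label{M:lip} If $a$ and $b$ have essential lifts to the cover corresponding to $U$ that meet $k$ times, then $d_U(a,b)\le 2k+C$. If $V\nest U$, then $\pi_V\pi_U\approx\pi_V$ where defined.
\item\label{M:beh} If $U$ and $V$ overlap and $a$ cuts both, then $d_U(a,\partial V)$ or $d_V(a,\partial U)$ is bounded.
\item\label{M:bgi} If $V\pnest U$, a geodesic of $\C(U)$ whose vertices all cut $V$ has bounded projection to $\C(V)$.
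\item\label{M:prod} Given a multicurve $\sigma$ and a mapping class $\phi$, there is $\phi'$ with $i(\phi'\mu,\sigma)$ bounded and $\pi_V(\phi')\approx\pi_V(\phi)$ for all $V$ not cut by $\sigma$. Let $U$ be a component of the complement of $\sigma$ or an annulus about a curve of $\sigma$. For every $\psi$ there is $f$ supported in $U$ with $\pi_V(f\phi')\approx\pi_V(\psi)$ for $V\nest U$, and $\pi_V(f\phi')\approx\pi_V(\phi')$ for all other $V$.
\item\label{M:hier} Let $Y$ be neither an annulus nor a pair of pants, and let $\phi\mu$ and $\psi\mu$ have bounded intersection with $\partial Y$. There are $\phi=\phi_0,\dots,\phi_n=\psi$ between $\phi$ and $\psi$, and curves $v_1,\dots,v_n$ in $Y$, such that $n\le Cd_Y(\phi,\psi)+C$ and both $\phi_{i-1}\mu$ and $\phi_i\mu$ have bounded intersection with $v_i\cup\partial Y$.
\item\label{M:uniq} Let $\lambda$ be a marking, let $f$ be a pure mapping class, and let $\mathcal U$ be an invariant set of curves. Suppose $d_V(\lambda,f\lambda)\le K$ for all $V$ other than annuli about curves of $\mathcal U$. Then $f$ is a product of at most $N(K,\lambda)$ factors, each a generator or a power of a twist about a curve in a fixed finite subset of $\mathcal U$.
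\item\label{M:cpt} A sequence $a_n$ of distinct curves or arcs has a subsequence along which $d_U(a_n,\mu)\to\infty$ for some fixed $U$.
\end{enumerate}
\end{thm}

Items \ref{M:lip} and \ref{M:bgi} are in \cite{MM2}, item \ref{M:beh} is in \cite{Beh}, and item \ref{M:prod} is the product structure in \cite{BKMM}. Items \ref{M:hier} and \ref{M:uniq} are obtained by resolving a hierarchy \cite{MM2}; for item \ref{M:uniq} see also \cite[Proposition 2.4]{BHSa}. For item \ref{M:cpt}, surger arcs to curves, pass to a Hausdorff limit, and let $U$ be the support of a minimal component \cite{Kla}.

\subsection{Hierarchically quasiconvex subgroups}

\begin{defn}[{\cite[Definition 5.1]{BHS2}}]\label{def:hqc}
A subgroup $G<\mcg(S)$ is \emph{hierarchically quasiconvex} if the sets $\pi_U(G)$ are uniformly quasiconvex and, for each $K$, the set of $\phi$ with $\pi_U(\phi)$ within $K$ of $\pi_U(G)$ for all $U$ lies in a finite neighborhood of $G$.
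\end{defn}

Until Section \ref{sec:apps}, $G$ is such a subgroup. Any $\phi$ between two elements of $G$ is near $G$. Thus hierarchy paths with ends in $G$ stay near $G$, and $G$ is finitely generated. A subsurface $U$ is \emph{active} if $\pi_U(G)$ is unbounded, and a curve is active if its annulus is. A multicurve $\sigma$ is \emph{close to $G$} if $\pi_U(\sigma)$ is near $\pi_U(G)$ for each $U$ that it cuts.

\begin{lem}\label{lem:hqc}
\begin{enumerate}
\item\label{G:gate} If $\sigma$ is close to $G$ and $g\in G$, there is a \emph{gate} $g'\in G$ with $i(g'\mu,\sigma)$ bounded and $\pi_V(g')\approx\pi_V(g)$ for all $V$ not cut by $\sigma$. One may also use a different $g$ for each component of $S-\sigma$.
\item\label{G:inactive} The projections of $G$ to inactive subsurfaces are uniformly bounded.
\item\label{G:fill} If $F$ is filled by a collection of active subsurfaces, then $\partial F$ is close to $G$.
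\item\label{G:supp} If $U\ne S$ is active, infinitely many elements of $G$ are supported in $U$. In particular, $G$ contains a bounded nonzero power of the twist about each active curve.
\end{enumerate}
\end{lem}

\begin{proof}
The element given by Theorem \ref{thm:MM}(\ref{M:prod}) has all of its projections near those of $G$, so it is near $G$. This proves (\ref{G:gate}). It follows that the multicurves close to $G$, for a given constant, form finitely many $G$-orbits.

Suppose $d_U(g,h)$ is large for some $g,h\in G$, and let $\partial U$ cut $V$. If $V$ overlaps $U$, then $\pi_V(\partial U)$ is near $\pi_V(g)$ or $\pi_V(h)$ by Theorem \ref{thm:MM}(\ref{M:beh}). If $U\pnest V$, it is near $[\pi_Vg,\pi_Vh]$ by Theorem \ref{thm:MM}(\ref{M:bgi}). So $\partial U$ is close to $G$, and such $U$ form finitely many orbits. This gives (\ref{G:inactive}). For (\ref{G:fill}), a subsurface cut by $\partial F$ is cut by $\partial U$ for some $U$ in the collection, and $\partial U$ is disjoint from $\partial F$.

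For (\ref{G:supp}), take a gate $g'$ for $\partial U$ and apply Theorem \ref{thm:MM}(\ref{M:prod}) with $\psi$ ranging over $G$. We get infinitely many $f$ supported in $U$ with $fg'$ near $G$. Infinitely many of the elements $fg'$ lie in one right coset of $G$, and the quotients of these lie in $G$.
\end{proof}

\subsection{Hierarchically hyperbolic groups}\label{sec:hhg}

We use the following form of the definition; see \cite[Definition 1.1 and Proposition 1.11]{BHS2}. Let a group act properly and cocompactly on a connected graph $\X$. A \emph{hierarchically hyperbolic group} (HHG) structure consists of:
\begin{itemize}
\item a set $\mathfrak S$ with a partial order $\nest$ and a symmetric irreflexive relation $\perp$, where unrelated pairs are called \emph{transverse};
\item uniformly hyperbolic spaces $\cH(V)$ for $V\in\mathfrak S$, and uniformly coarsely Lipschitz, coarsely onto maps $\hp_V\colon\X\to\cH(V)$;
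\item uniformly bounded sets $\rho^V_W\subset\cH(W)$ whenever $V\pnest W$ or $V$ is transverse to $W$.
\end{itemize}
These data must be equivariant, with finitely many orbits in $\mathfrak S$. Writing $\hd_V$ for distance in $\cH(V)$, the following must hold with uniform constants.
\begin{enumerate}
\item (Relations) There is a unique maximal element and chains have bounded length. Orthogonal elements are not nested, and $V\nest W\perp U$ implies $V\perp U$.
\item (Containers) If $V\nest W$, the elements nested in $W$ and orthogonal to $V$, if there are any, are all nested in one element $T\pnest W$.
\item (Consistency) If $U$ and $V$ are transverse, then $\hd_U(x,\rho^V_U)$ or $\hd_V(x,\rho^U_V)$ is bounded. If $U\nest V$, then $\rho^U_W\approx\rho^V_W$ whenever both are defined.
\item (Bounded geodesic image) If $V\pnest W$ and $\hd_V(x,y)$ is large, each geodesic from $\hp_Wx$ to $\hp_Wy$ passes near $\rho^V_W$.
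\item (Large links) Given $W,x,y$, there are at most $C\hd_W(x,y)+C$ elements $T_i\pnest W$ such that each $V\pnest W$ with $\hd_V(x,y)$ large is nested in some $T_i$.
\item (Partial realization) Given pairwise orthogonal $V_j$ and points $p_j\in\cH(V_j)$, some $x$ has $\hp_{V_j}(x)\approx p_j$ for all $j$, and $\hp_W(x)\approx\rho^{V_j}_W$ whenever the latter is defined.
\item (Uniqueness) A bound on all the $\hd_V(x,y)$ gives a bound on $d_\X(x,y)$.
\end{enumerate}

\section{A sketch of the proof}\label{sec:sketch}

A point of $E_G$ is coarsely a pair $(g,t)$, where $g\in G$ and $t$ lies in the universal cover $\HH$ of $S$. It is drawn as the geodesic pair of curves $g\mu$, with the marked point at the image of $t$. Changing $g$ moves along a section, and changing $t$ moves in a fiber.

The index set is built from two kinds of subsurfaces of $S^z$. The \emph{horizontal} ones miss $z$ and lie over subsurfaces filled by active subsurfaces of $S$. For these we use the usual subsurface projection, followed by closest point projection to the image of $G$. The \emph{vertical} ones contain $z$ and are cut out by the boundaries of the horizontal ones. Their curve graphs collapse too much of the fiber, so we replace them with graphs obtained by coning off $E_G$ only along the product regions that $E_G$ actually has.

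To show that such a graph is hyperbolic, we guess that the geodesic from $(g,p)$ to $(h,q)$ visits the section through each $t\in[p,q]$ in turn. The part of that section it follows is read off from a hyperbolic graph $Z$ of curves on $S^z$. The key point is Lemma \ref{lem:acyl}: a section that stays near the ladder over $[p,q]$ in $Z$ for a long time is also near it in our finer graph. The guessed geodesics then give the bounded geodesic image axiom, which implies consistency and large links. Uniqueness follows by taking a limit in the closed disc $\HH\cup\partial\HH$.

\section{Cells, sections, and ladders}\label{sec:cells}

\subsection{Curves and subsurfaces as convex sets}

Fix a hyperbolic metric on $S$ and a lift of $z$ to $\HH$, and put $\Gamma=\pi_1(S,z)$. A \emph{line} always means a lift of a simple closed geodesic. The lines of a multicurve $a$ cut $\HH$ into closed convex \emph{cells}, which are the vertices of the tree dual to $a$. For $t\in\HH$, draw $a$ as a geodesic and push the marked point along the image of a path from the chosen lift of $z$ to $t$. Call the resulting multicurve on $S^z$ $\sigma_t(a)$. If $t$ lies on a line of $a$, we choose either adjacent cell.

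By \cite[Section 7]{KLS}, this identifies curves on $S^z$ with pairs consisting of a curve on $S$ and one of its cells, and adjacent cells give disjoint curves. A bar denotes the image in $S$ of a line, or of a curve or subsurface of $S^z$. Curves $a,b$ on $S^z$ are \emph{aligned} if their cells meet, and then $i(a,b)=i(\bar a,\bar b)$.

The group $\mcg(S;z)$ acts on $\partial\HH$ through automorphisms of $\Gamma$. It therefore acts on lines and cells, compatibly with its action on curves. Whether two convex sets bounded by lines meet is determined by their limit sets, so the action preserves this relation. The action does not extend to $\HH$, and we use points of $\HH$ only to make estimates.

A subsurface of $S^z$ is \emph{vertical} if it contains $z$ and \emph{horizontal} otherwise. A vertical $W$ is determined by the subgroup $\Gamma_W=\pi_1(\bar W,z)$, and we let $\Omega_W$ be the convex hull of its limit set. If $\bar W$ is an annulus, then $\Omega_W$ is a line $\ell$; we call $W$ \emph{thin} and write $W=W_\ell$. Otherwise $W$ is \emph{wide} and $\Omega_W$ is a lift of $\bar W$.

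Each boundary line $\ell$ of a wide $W$ bounds a closed half-plane $H_\ell$ on the side away from $\Omega_W$. It also determines a \emph{cusp curve} $c_\ell$, which divides $W$ into $W_\ell$ and a horizontal subsurface $V_\ell$ with $\bar V_\ell=\bar W$. The cusp curves are exactly the curves in $W$ that become peripheral in $\bar W$.

For horizontal $V$, let $V^*$ be the complementary component containing $z$, and put $\Omega_V=\Omega_{V^*}$. If $V$ is not an annulus, we identify $\C(V)$ with $\C(\bar V)$. Drawing everything geodesically shows that
\begin{equation}\label{eq:hor}
\pi_V(\sigma_t(a))\approx\pi_{\bar V}(a)\qquad\text{for }t\in\Omega_V.
\end{equation}

The lines of $\phi\mu$ cut $\HH$ into compact convex cells. Let $Q_\phi$ be the dual graph. These graphs are all isomorphic and are quasi-isometric to $\Gamma$. A geodesic segment of $\HH$ crosses each line at most once, so it traces a geodesic in $Q_\phi$. Thus triangles are uniformly thin, and convex sets uniformly quasiconvex, in every $Q_\phi$.

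\begin{lem}\label{lem:walls}
Let $K\subset\HH$ be convex, let $t'\in K$ be closest to $t$ in $Q_\phi$, and let $i(a,\phi\mu)$ be bounded. All but boundedly many lines of $a$ that separate $t$ from $t'$ also separate $t$ from $K$. In particular, if no line of $\phi\mu$ separates $t$ from $K$, then $t$ is near $K$ in $Q_\phi$.
\end{lem}

\begin{proof}
A line that meets both $[t,t']$ and $K$ passes near $t'$ in $Q_\phi$, because $t'$ is a closest point. Each cell of $\phi\mu$ meets boundedly many lines of $a$.
\end{proof}

\subsection{Estimates for subsurface projections}

\begin{lem}\label{lem:cusp}
Let $\ell$ be a boundary line of a wide $W$, and let $a$ be a curve whose cell meets $H_\ell$. Each component of $a\cap W$ meets $c_\ell$ at most twice. Hence $\pi_V(a)\approx\pi_V(c_\ell)$ for every $V\nest W$ cut by both curves.
\end{lem}

\begin{proof}
If the cell meets $\ell$, draw $\bar a$ and $\partial\bar W$ as geodesics and place the marked point in the cell next to $\ell$. Then $c_\ell$ bounds a thin collar and the claim is clear.

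Let $\mathcal O$ be the set of curves whose cells miss $\Omega_W$. Put $a\in\mathcal O$ in minimal position with $\partial W$ on $S^z$. They form a bigon on $S$, since otherwise they could be straightened together and the cell would meet $\Omega_W$. An innermost bigon contains $z$, so some arc of $a\cap W$ cuts a marked disc off $W$. This disc and the boundary component it touches are enclosed by a cusp curve $c_{\Lambda(a)}$, and each component of $a\cap W$ meets this curve at most twice. It remains to show that $\Lambda(a)=\ell$ when the cell of $a$ lies in $H_\ell$.

Disjoint arcs that cut off marked discs are isotopic. So $\Lambda$ is well defined and agrees on disjoint members of $\mathcal O$. If a line of a curve $b$ bounds a half-plane $H$ in the interior of $H_\ell$, then $\Lambda$ therefore takes a single value $\Lambda(H)$ on the cells of $b$ in $H$.

Let $H,H'$ be two such half-planes, for curves $b,b'$, whose open ideal intervals overlap. Join $b$ to $b'$ by a path in $\C(S)$. Choose a lift of a filling closed geodesic with an endpoint in the overlap. For $t$ far along this lift, the cells at $t$ of all curves of the path lie in $H\cap H'$. Applying $\sigma_t$ to the path gives $\Lambda(H)=\Lambda(H')$. These open intervals cover the open ideal interval of $H_\ell$, which is connected. So $\Lambda$ is constant on the members of $\mathcal O$ with cells in $H_\ell$. By equivariance its value is fixed by the stabilizer of $\ell$, and hence equals $\ell$.
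\end{proof}

Suppose $\bar W$ is a pair of pants. Then $\ell\mapsto c_\ell$ is a bijection from boundary lines to vertices of the Farey graph $\C(W)$. Join two boundary lines when a lift of a seam runs between them. This gives a Farey graph, drawn in the plane, which maps simplicially into $\C(W)$. In both graphs each edge lies in exactly two triangles, so the map is an isomorphism.

\begin{lem}\label{lem:section}
Let $V$ be a subsurface of $S^z$, and let $a,b$ be aligned curves such that $\bar a$ and $\bar b$ cut $\bar V$. Then $d_V(a,b)\le Cd_{\bar V}(\bar a,\bar b)+C$.
\end{lem}

\begin{proof}
We may assume that $V$ is not a pair of pants and that $\bar a\neq\bar b$. Write $U=\bar V$, $a=\sigma_t(\bar a)$, and $b=\sigma_t(\bar b)$. The cover of $S^z$ corresponding to $V$ covers the cover $S_U$ of $S$ minus the preimage of the marked point. Suppose no lift of $\bar a$ to $S_U$ is closed. Then lifts of $a$ inject into $S_U$. By Theorem \ref{thm:MM}(\ref{M:lip}), $d_V(a,b)\le 2k+C$, where $k$ is the largest number of intersections between geodesic lifts of $\bar a$ and $\bar b$ to $S_U$.

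A lift lying in a funnel of $S_U$ meets any other lift at most twice. Indeed, its preimages in $\HH$ bound disjoint half-planes, and a geodesic enters at most two of them. So only lifts that meet the core matter.

If $U$ is an annulus, then $k\le d_U(\bar a,\bar b)+C$ and we are done. If $U$ has positive complexity, take a geodesic $u_0,\dots,u_n$ in $\C(U)$ from $\pi_U(\bar a)$ to $\pi_U(\bar b)$. The curves $\sigma_t(u_j)$ cut $V$, and consecutive ones meet at most twice. Either $u_0=\bar a$, or each arc of $\bar a\cap U$ meets $u_0$ boundedly often and the first paragraph bounds $d_V(a,\sigma_t(u_0))$. The same holds at the other end.

Finally let $U$ be a pair of pants, so that $V$ is wide. If the two cells meet a common $H_\ell$, use Lemma \ref{lem:cusp}. Otherwise their intersections with $\Omega_V$ meet, and neither contains the other, since each reaches a boundary line. So an arc in the frontier of one crosses an arc in the frontier of the other, and the four ends lie on distinct boundary lines. The two end lines of a lifted simple arc are within distance 2 in the planar graph of seams. By planarity all four lines are at bounded distance in $\C(V)$, and Lemma \ref{lem:cusp} finishes the proof.
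\end{proof}

Let $\ell$ be a line whose stabilizer is generated by $\gamma$. Choose a line of $\mu$ crossing $\ell$. Its $\gamma$-translates cut the closed disc, minus the ends of $\ell$, into strips. Numbering these in order defines the \emph{height} $\theta_\ell$. It has three elementary properties.
\begin{itemize}
\item[(H1)] If a line bounds a half-plane $H$ disjoint from $\ell$, then $\theta_\ell(H)$ has diameter at most 2, since $H$ misses its translates.
\item[(H2)] If $a$ crosses $\bar\ell$, each cell of $a$ lies between two consecutive translates of a line crossing $\ell$. Its heights therefore have diameter at most $d_{\bar\ell}(a,\mu)+C$.
\item[(H3)] If $t\in[p,q]$ and $\theta_\ell(t)$ differs by more than 2 from both $\theta_\ell(p)$ and $\theta_\ell(q)$, then no line separates $t$ from $\ell$. This follows from (H1).
\end{itemize}

\begin{lem}\label{lem:shadow}
Let $V$ be an annulus in $S^z$, let $\ell$ be a side of $\Omega_V$, and let $I$ be the open ideal interval of $\ell$ away from $\Omega_V$. There is a uniform quasi-isometry $\C(V)\to\ZZ$ with the following property. If $a$ cuts $V$ and a side of its cell has an endpoint $\xi\in I$, then $\pi_V(a)\approx\theta_\ell(\xi)$. In particular, if $t$ lies on that side of $\ell$ and some line separates it from $\ell$, then $\pi_V(\sigma_t(\phi\mu))\approx\theta_\ell(t)$ for every $\phi$.
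\end{lem}

\begin{proof}
Choose a wide $W$, with $\bar W$ a pair of pants, that borders $\ell$ on the side of $I$. The core of $V$ is $c_\ell$. The seams leaving $\ell$ end on lines $\ell_j$, in order, with $\gamma\ell_j=\ell_{j+2}$, and the $c_{\ell_j}$ are the Farey neighbors of $c_\ell$. Any further boundary line $\ell'$ is separated from $\ell$ by a seam joining some $\ell_j$ to $\ell_{j+1}$. So $\pi_V(c_{\ell'})\approx\pi_V(c_{\ell_j})$ and $\theta_\ell(\ell')\approx\theta_\ell(\ell_j)$. Since $\gamma$ acts on $\C(V)$ as a twist, we may normalize so that $\pi_V(c_{\ell'})\approx\theta_\ell(\ell')$ for all boundary lines $\ell'\neq\ell$.

A pair of pants has no simple closed geodesic in its interior. So the line ending at $\xi$ eventually lies in some $H_{\ell'}$ with $\ell'\ne\ell$. Now apply Lemma \ref{lem:cusp} and (H1). For the last statement, a cell meeting a half-plane has a side with an endpoint in the ideal interval of that half-plane.
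\end{proof}

\begin{lem}\label{lem:cross}
Let $U\pnest S$, and let $\ell_1,\ell_2,\ell_3$ be lines of $\partial U$ crossed consecutively by a geodesic. If $a$ and $b$ cut $U$, and each has a cell meeting all three lines, then $d_U(a,b)$ is bounded.
\end{lem}

\begin{proof}
If $U$ is not an annulus, two consecutive lines bound a lift of $U$. The essential arc joining them can be homotoped off $a\cap U$ and off $b\cap U$. Its geodesic representative can be surgered to a simple essential arc or curve missing both.

If $U$ is an annulus, the cell of $a$ lies between consecutive translates of a line crossing $\ell_2$, and it has ideal points beyond $\ell_1$ and beyond $\ell_3$. So the heights $\theta_{\ell_2}$ of the ends of that line are near those of $\ell_1$ and $\ell_3$. This determines $\pi_U(a)$ up to bounded error, and likewise $\pi_U(b)$.
\end{proof}

\subsection{Surviving curves}

Let $W$ be wide, and suppose $Y=\bar W$ is not a pair of pants. Let $Z$ be the graph whose vertices are the curves in $W$ other than cusp curves. Two are adjacent if they are aligned and their images are equal or adjacent in $\C(Y)$. For $t\in\Omega_W$, the map $\sigma_t\colon\C(Y)\to Z$ is a 1-Lipschitz section of the 1-Lipschitz map $a\mapsto\bar a$, so it is an isometric embedding. For $p,q\in\Omega_W$, the \emph{ladder} $\LL[p,q]$ is the set of vertices whose cells meet $[p,q]$.

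\begin{lem}\label{lem:Z}
\begin{enumerate}
\item\label{Z:hyp} $Z$ is uniformly hyperbolic. A bound on $d_W$ and on all the $d_{V_\ell}$ gives a bound on $d_Z$.
\item\label{Z:ret} There is a 1-Lipschitz retraction $Z\to\LL[p,q]$, so ladders are uniformly quasiconvex. For $r\in\Omega_W$, it takes $\sigma_r$ to a section whose values are pairwise aligned.
\item\label{Z:cusp} For $t$ on a boundary line $\ell$, the map $\pi_{V_\ell}$ is near the closest point projection to $\sigma_t(\C(Y))=\C(V_\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Z:hyp}) The graph $Z$ is connected and invariant under the mapping class group of $W$, and adjacent vertices meet at most twice. Distinct cusp curves intersect, so the only subsurfaces with curve graphs that are cut by every vertex are $W$ and the $V_\ell$. None is an annulus and no two are disjoint. By Vokes \cite[Theorem 1.1, Corollaries 1.2 and 1.5]{Vok}, such a graph is hyperbolic and is hierarchically hyperbolic with respect to these subsurfaces. In particular it satisfies the distance formula.

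(\ref{Z:ret}) Send a cell to the closest cell in its dual tree that meets $[p,q]$. If the original cell contains a point $r$, the new one meets all three sides of the triangle $pqr$. Two closed convex sets that meet all three sides must intersect, since no geodesic strictly separates each pair of vertices. So aligned curves go to aligned curves.

(\ref{Z:cusp}) Let $u\in Z$, $u'\in\pi_{V_\ell}(u)$, and $v\in\C(V_\ell)$. A hierarchy path from $u$ to $u'$ has bounded projection to $V_\ell$. A geodesic from $u'$ to $v$ in $\C(V_\ell)$ has bounded projection to $W$ and to the other $V_{\ell'}$. By the distance formula their concatenation is a uniform quasigeodesic. Hence $u'$ is near $[u,v]$ for every $v$.
\end{proof}

\section{The domains and their projections}\label{sec:domains}

\subsection{A model for $E_G$}

Let $\X$ have as vertices the pairs $(g,D)$, where $g\in G$ and $D$ is a cell of $g\mu$. A vertex determines a pair of curves filling $S^z$, and hence has subsurface projections. A vertex \emph{meets} a convex set if the cells of both of its curves do. Two vertices are \emph{aligned} if each curve of one is aligned with each curve of the other. The edges of $\X$ are the edges of the graphs $Q_g$, together with all aligned pairs lying over adjacent vertices of a fixed Cayley graph of $G$. For $t\in\HH$ we write $(g,t)$ for a vertex whose cell contains $t$.

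\begin{lem}\label{lem:points}
If $x=(g,D)$ meets a convex set $K$, then $x$ is near $(g,t)$ in $Q_g$ for some $t\in K$. If $x$ is aligned with $y=(h,D')$, there is $t$ such that $x$ is near $(g,t)$ in $Q_g$ and $y$ is near $(h,t)$ in $Q_h$.
\end{lem}

\begin{proof}
The first statement is Lemma \ref{lem:walls}. For the second, let $K$ be the convex hull of the cells in a large ball about $x$ in $Q_g$; it is bounded in $Q_g$. By the first statement, the cell of each curve of $y$ meets $K$. Now apply the first statement to $y$ and $K$.
\end{proof}

It follows that $\X$ is connected and locally finite. The group $E_G$ acts on it freely on vertices and cocompactly.

\subsection{Domains}

Let $\mathfrak F$ be the set of subsurfaces of $S$ filled by collections of active subsurfaces, and let $\A$ be the set of their boundary curves.

\begin{defn}
A horizontal subsurface $V$ is a \emph{domain} if $\bar V\in\mathfrak F$. A vertical subsurface $W$ is a \emph{domain} if $\Gamma_W$ is the intersection of the stabilizers of finitely many cells of curves in $\A$, or if $W=W_\ell$ for a boundary line $\ell$ of such a domain. The empty intersection gives $S^z$. We say $V$ is \emph{compatible with} $T$ if $V\nest T$ or $V\perp T$. For vertical $V$, this means $\Omega_V\subseteq\Omega_T$.
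\end{defn}

A nontrivial intersection of cell stabilizers is the fundamental group of a complementary component of a finite union of geodesics, or of one of these geodesics. So it has the form $\Gamma_W$. These subgroups are closed under taking roots. Hence the groups $\Gamma_W$ of vertical domains are closed under nontrivial intersection. Note also that $V^*$ is a domain whenever $V$ is a horizontal domain.

For every domain $T$, the multicurve $\partial\bar T$ is close to $G$. For horizontal $T$ this is Lemma \ref{lem:hqc}(\ref{G:fill}). For vertical $T$, a subsurface cut by $\partial\bar T$ is cut by one of the defining curves in $\A$, and that curve is disjoint from $\partial\bar T$.

Choose $N_0$ so that Lemma \ref{lem:hqc}(\ref{G:gate}) gives $i(g'\mu,\sigma)\le N_0$ for every multicurve $\sigma$ made of such boundary curves. Define
\[P_T=\{x=(g,D): i(g\mu,\partial\bar T)\le N_0\text{ and }x\text{ meets }\Omega_T\}.\]
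The curves of a vertex in $P_T$ have bounded intersection with $\partial T$.

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item\label{L:meet} If some domains have pairwise disjoint or equal boundary curves, then their sets $P_T$ have a common vertex.
\item\label{L:join} Overlapping domains $V_1,V_2$ are nested in a domain $V_1\vee V_2$ with the following property. If both are nested in a domain $T$, or both are orthogonal to $T$, then so is $V_1\vee V_2$. If $V_1,V_2$ fill a horizontal subsurface, then this subsurface is $V_1\vee V_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{L:meet}) Let $W_0$ be the component containing $z$ of the complement of all the boundary curves. Take $t\in\Omega_{W_0}$, and take a gate $g$ for the image of these curves. Then $(g,t)$ works.

(\ref{L:join}) Let $F$ be the subsurface filled by $V_1\cup V_2$. If $F$ is horizontal, then $\bar F\in\mathfrak F$ and we take $F$. Otherwise take the smallest vertical domain containing $F$. If $V_1$ and $V_2$ are orthogonal to $T$ in this case, then $T$ is horizontal and $F\nest T^*$.
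\end{proof}

\subsection{The spaces $\cH(V)$}

\textbf{Horizontal domains.} If $V$ is an annulus, put $\cH(V)=\C(V)$ and $\hp_V=\pi_V$. Otherwise let $\cH(V)$ be a uniform neighborhood of $\pi_{\bar V}(G)$ in $\C(V)$, large enough to be connected and quasi-isometrically embedded. Let $\hp_V$ be $\pi_V$ followed by closest point projection to $\pi_{\bar V}(G)$.

\medskip
\noindent\textbf{Thin domains.} If $\bar\ell$ is active, let $\cH(W_\ell)$ be a point. Otherwise its vertices are the lines of $g\mu$, for $g\in G$, that cross $\ell$. The \emph{band} of such a line $\ell'$ is the closed region between $\gamma^{-1}\ell'$ and $\gamma\ell'$, where $\gamma$ generates the stabilizer of $\ell$. Two lines are adjacent if one meets the band of the other. Let $\hp_{W_\ell}(g,D)$ be the set of lines of $g\mu$ whose bands contain $D$. By (H2) and Lemma \ref{lem:hqc}(\ref{G:inactive}), the height is a uniform quasi-isometry $\cH(W_\ell)\to\ZZ$, and
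\begin{equation}\label{eq:thin}
\hp_{W_\ell}(g,t)\approx\theta_\ell(t).
\end{equation}

\noindent\textbf{Wide domains.} The graph $\cH(W)$ has the same vertices as $\X$, and $\hp_W$ is the identity. Vertices $x=(g,D)$ and $y=(h,D')$ are adjacent if one of the following holds.
\begin{itemize}
\item[(E1)] $g=h$, and $x$ and $y$ are adjacent in $Q_g$.
\item[(E2)] $x$ and $y$ are aligned, and $d_{\bar W}(g,h)\le K_0$.
\item[(E3)] $x$ and $y$ both meet $H_\ell$, for some boundary line $\ell$.
\item[(E4)] $x,y\in P_T$ for some vertical domain $T$ with $W\not\nest T$.
\end{itemize}
Here $K_0$ is large compared with the quasiconvexity constant of the sets $\pi_U(G)$, and is large enough that edges of $\X$ are edges of $\cH(W)$.

\medskip
All of these definitions are $E_G$-equivariant, and the maps $\hp_V$ are uniformly coarsely Lipschitz. They are coarsely onto, by (\ref{eq:hor}), (\ref{eq:thin}), and Lemma \ref{lem:hqc}(\ref{G:supp}).

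\begin{lem}\label{lem:basic}
Let $V$ be a domain.
\begin{enumerate}
\item\label{B:sec} $\hd_V((g,t),(h,t))\le Cd_{\bar V}(g,h)+C$.
\item\label{B:rho} If $V$ is not compatible with a domain $T$, then $\hp_V(P_T)$ is bounded.
\item\label{B:half} Let $\ell$ be a boundary line of a wide domain $W$. If $V\nest W$ is not compatible with $W_\ell$, then $\hp_V$ is bounded on the set of vertices meeting $H_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $V$ is horizontal. Then (\ref{B:sec}) is Lemma \ref{lem:section}, (\ref{B:rho}) holds because $\partial T$ cuts $V$, and (\ref{B:half}) is Lemma \ref{lem:cusp}.

Suppose $V$ is wide. Then (\ref{B:sec}) follows from (E2) and the quasiconvexity of $\pi_{\bar V}(G)$. Item (\ref{B:rho}) follows from (E4), since $P_T\subseteq P_{T^*}$ for horizontal $T$. Item (\ref{B:half}) follows from (E3), since $H_\ell$ lies beyond a boundary line of $V$.

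Suppose $V=W_{\ell'}$ with $\bar\ell'$ inactive. We use (\ref{eq:thin}) and Lemma \ref{lem:points}. Item (\ref{B:sec}) is immediate and (\ref{B:half}) is (H1). For (\ref{B:rho}), use (H2) if $\partial\bar T$ crosses $\bar\ell'$, and (H1) otherwise.
\end{proof}

The next lemma says that an edge of $\cH(W)$ can change projections substantially only within boundedly many product regions. Call a pair of vertices a \emph{trivial step} in $W$ if their $\hd_V$-distance is bounded for all domains $V\nest W$. Let $T$ be a vertical domain with $W\not\nest T$. Call a pair a \emph{step of type $T$} if both vertices project near $\hp_V(P_T)$ for every domain $V\nest W$ not compatible with $T$. This includes $V=W$.

\begin{lem}\label{lem:edges}
Let $W$ be a wide domain. The ends of each edge of $\cH(W)$ are joined by boundedly many steps, each of which is trivial or has a type.
\end{lem}

\begin{proof}
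An (E1) edge is trivial and an (E4) edge has type $T$. An (E3) edge has type $W_\ell$ by Lemma \ref{lem:basic}(\ref{B:half}). For (E2), Lemma \ref{lem:points} lets us assume that the ends are $(g,t)$ and $(h,t)$. Put $Y=\bar W$, and call two elements of $G$ \emph{neutral} if their $d_U$-distance is bounded for all $U\nest Y$.

Suppose first that $g$ and $h$ are neutral, as is automatic when $Y$ is a pair of pants. By Lemma \ref{lem:basic}(\ref{B:sec}) and (\ref{eq:thin}), the only projections that can differ are those to annuli about cusp curves $c_\ell$. If one of these differs by a large amount, Lemma \ref{lem:shadow} shows that $t\in H_\ell$ or that no line separates $t$ from $\ell$. In both cases the two vertices meet $H_\ell$, and the step has type $W_\ell$.

In general, replace $g$ and $h$ by their gates for $\partial Y$; these are neutral moves. Theorem \ref{thm:MM}(\ref{M:hier}) then reduces us to the case where $g\mu$ and $h\mu$ have bounded intersection with a curve $v$ in $Y$. Let $\mathcal U$ be the set of active $U\nest Y$ not cut by $v$. If $\mathcal U$ is empty, then $g$ and $h$ are neutral. Otherwise let $u$ be a boundary curve of a component of the subsurface filled by $\mathcal U$, chosen to be non-peripheral in $Y$. Then $u\in\A$, $i(u,v)=0$, and $u$ cuts no member of $\mathcal U$.

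Let $g',h'$ be gates of $g,h$ for $u$. An active $U\nest Y$ cut by $u$ is also cut by $v$, so $\pi_U(g)\approx\pi_U(v)\approx\pi_U(u)\approx\pi_U(g')$. Hence $g,g'$ are neutral, and so are $h,h'$. Finally, $(g',t)$ and $(h',t)$ lie in $P_T$, where $\Omega_T$ is the cell of $u$ containing $t$.
\end{proof}

\section{Hyperbolicity of the wide spaces}\label{sec:hyp}

Fix a wide domain $W$, and put $Y=\bar W$ and $\Omega=\Omega_W$. It is convenient to use the graph $\cH'$ with vertex set $G\times\Omega$, in which $(g,t)$ and $(h,t')$ are adjacent in each of the following cases.
\begin{itemize}
\item[(a)] $t=t'$ and $d_Y(g,h)\le K_0$.
\item[(b)] $g=h$, and $t,t'$ lie in a common cell of $g\mu$.
\item[(c)] $t,t'$ lie on a common boundary line. We call this a \emph{cusp edge}.
\item[(d)] $t,t'\in\Omega_T$, and both $g\mu$ and $h\mu$ meet $\partial\bar T$ at most $N_0$ times. Here $T$ is a vertical domain such that $\Omega_T$ meets the interior of $\Omega$ but does not contain $\Omega$.
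\end{itemize}

The natural map $\cH'\to\cH(W)$ is a uniform quasi-isometry, and we identify the two graphs coarsely. An inverse replaces $t$ by the nearest point of $\Omega$. Indeed, by Lemma \ref{lem:points} an edge of $\cH(W)$ is a bounded sequence of moves that either fix $t$ or keep it in a convex set $K$, which is a cell, an $H_\ell$, or an $\Omega_T$. Either $K$ lies in some $H_\ell$, or each point of $K$ is sent into $K\cap\Omega$ or onto a boundary line that meets $K$.

\begin{prop}\label{prop:hyp}
The graph $\cH(W)$ is uniformly hyperbolic. A geodesic from $x=(g,p)$ to $y=(h,q)$ in $\cH'$ is Hausdorff close to a set $L(x,y)\subseteq G\times[p,q]$ that contains a vertex over every $t\in[p,q]$.
\end{prop}

If $Y$ is inactive, or a pair of pants, take $L(x,y)=G\times[p,q]$. By Lemma \ref{lem:basic}(\ref{B:sec}), the first coordinate matters only up to bounded distance. Triangles are thin in each $Q_g$ and the sets in (b)--(d) are convex, so Proposition \ref{prop:guess} applies. For the rest of this section we assume that $Y$ is active.

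Choose $\beta(g)\in\pi_Y(g)$ for each $g\in G$, and let $B=\beta(G)$, a quasiconvex subset of $\C(Y)$. Define $\zeta\colon\cH'\to Z$ by $\zeta(g,t)=\sigma_t(\beta(g))$. By Lemma \ref{lem:section},
\begin{equation}\label{eq:zeta}
\pi_{V_\ell}(x)\approx\pi_{V_\ell}(\zeta x)\quad\text{for every boundary line }\ell.
\end{equation}

Edges of types (a), (b), and (d) have bounded image under $\zeta$. This is clear for (a). In the other two cases, some curve $a$ cuts $Y$, projects near $\beta(g)$ and $\beta(h)$, and has a cell containing both $t$ and $t'$. By Lemma \ref{lem:section}, the images of both ends project near $\sigma_t(a)$ in $W$ and in each $V_\ell$. Now use Lemma \ref{lem:Z}(\ref{Z:hyp}).

\subsection{Sections that follow a ladder}

\begin{lem}\label{lem:acyl}
For each $R$ there is $\Delta$ with the following property. Let $p,q,r\in\Omega$ and $b_1,b_2\in B$, and suppose $\sigma_r([b_1,b_2])$ lies within $R$ of $\LL[p,q]$ in $Z$. Let $b\in[b_1,b_2]$ be at least $\Delta$ from both ends. Then there are $g\in G$ and $t\in[p,q]$ such that
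\[d_Y(\beta(g),b)\le\Delta,\qquad d_{\cH'}((g,r),(g,t))\le\Delta,\qquad d_Z(\zeta(g,r),\zeta(g,t))\le\Delta.\]
\end{lem}

\begin{proof}
Let $s$ be the retraction of the section $\sigma_r$ to the ladder. For $a$ near $[b_1,b_2]$ we have $d_Z(\sigma_r(a),s(a))\le R_1$, where $R_1=2R+C$. Call $U\pnest Y$ \emph{central} if it has a non-peripheral boundary curve within $R_1+C_1$ of $b$. Here $C_1$ is a large constant independent of $R$. Taking $\Delta$ large, we arrange that all curves within $R_1$ of $b_i$ cut each central $U$. From now on, bounds may depend on $R$.

\medskip
\emph{Case 1: $d_U(b_1,b_2)$ is large for some central $U$.} Then $U$ is active by Lemma \ref{lem:hqc}(\ref{G:inactive}). Consider the lines of $\partial U$ that separate $r$ from $[p,q]$. A geodesic in $Z$ from $\sigma_r(b_i)$ to $s(b_i)$ gives a chain of at most $R_1+1$ cells, with consecutive cells meeting, that joins $r$ to $[p,q]$. Each of the lines meets a cell of each chain. If there were more than $3(R_1+1)^2$ lines, one cell from each chain would meet the same three consecutive lines. Lemma \ref{lem:cross} would then bound $d_U(b_1,b_2)$.

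So some $t\in[p,q]$ is separated from $r$ by boundedly many lines of $\partial U$. Let $g$ be a gate for $\partial U$. The cells of $\partial U$ come from vertical domains, so $(g,r)$ and $(g,t)$ are joined by boundedly many edges of type (d). All three estimates follow.

\medskip
\emph{Case 2: $d_U(b_1,b_2)$ is bounded for all central $U$.} Apply Theorem \ref{thm:MM}(\ref{M:hier}) to gates for $\partial Y$ of elements of $G$ lying over $b_1$ and $b_2$. This gives $g\in G$ such that $i(g\mu,\partial Y)$ is bounded, $\beta(g)\approx b$, and $d_U(g,b_1)$ is bounded for all central $U$. Let $t\in[p,q]$ be closest to $r$ in $Q_g$. Let $\nu$ be a set of curves that fills $Y$ and has bounded intersection with $g\mu$.

For $a\in\nu$, Lemma \ref{lem:walls} shows that $s(a)$ and $\sigma_t(a)$ are at bounded distance in the tree dual to $a$. So $\sigma_r(a)$ and $\sigma_t(a)$ are joined in $Z$ by a path of length at most $R_1+C$, with $C$ independent of $R$. This gives the estimate in $Z$.

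We claim that $d_V((g,r),(g,t))$ is bounded for every subsurface $V\nest W$ other than the annuli about cusp curves. Choose $a\in\nu$ cutting $\bar V$. It is enough to bound $d_V(\sigma_r(a),\sigma_t(a))$. If $\bar V=Y$, or if $\bar V$ is not central, every vertex of the path above cuts $V$, and we are done. If $\bar V$ is central, then
\[\pi_V(\sigma_r(a))\approx\pi_V(\sigma_r(b_1))\approx\pi_V(s(b_1))\approx\pi_V(s(a))\approx\pi_V(\sigma_t(a)).\]
The first and third estimates use Lemma \ref{lem:section} and Lemma \ref{lem:Z}(\ref{Z:ret}). The other two use short paths whose vertices all cut $V$. This proves the claim.

Since $i(g\mu,\partial Y)$ is bounded, there is $f\in\Gamma_W$ with $f\cdot(g,t)$ near $(g,r)$ in $Q_g$. Regard $f$ as a point push in the pure mapping class group of $W$. Apply Theorem \ref{thm:MM}(\ref{M:uniq}) to the set of cusp curves and to a marking of $W$ having bounded intersection with $(g,t)$. Up to $\mcg(S;z)$ there are finitely many such configurations, so the constants are uniform. We find that $f$ is a bounded product of generators and powers of twists about cusp curves.

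A twist about $c_\ell$ is a push that stabilizes $\ell$. Moving the generators to the right by conjugation, we write $f$ as a bounded product of elements of $\Gamma_W$. Each factor lies in a fixed finite set or stabilizes one of a fixed finite set of boundary lines. By (E1) and (E3), each factor moves $(g,t)$ a bounded distance in $\cH(W)$. Hence so does $f$.
\end{proof}

\subsection{Guessing geodesics}

Let $\pp_B$ be closest point projection to $B$ in $\C(Y)$. For $t\in\Omega$, let $\pp_t(x)\in B$ be such that $\sigma_t(\pp_tx)$ is a closest point of $\sigma_t(B)$ to $\zeta x$ in $Z$. For $x=(g,p)$ and $y=(h,q)$, define
\[L(x,y)=\{(k,t): t\in[p,q]\text{ and }\beta(k)\text{ is within }R_0\text{ of }[\pp_tx,\pp_ty]\},\]
where $R_0$ is a quasiconvexity constant for $B$. This set contains $x$ and $y$. We will use the following property of projections:
\begin{equation}\label{eq:proj}
\sigma_t(c)\text{ is near }[\zeta x,\zeta y]\quad\Longrightarrow\quad\pp_B(c)\text{ is near }[\pp_tx,\pp_ty].
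\end{equation}

\begin{lem}\label{lem:slices}
\begin{enumerate}
\item\label{S:slice} If $t\in[p,q]$ and $b\in[\pp_tx,\pp_ty]$, there is $c\in\C(Y)$ with $\sigma_t(c)$ near $[\zeta x,\zeta y]$ and $\pp_B(c)\approx b$.
\item\label{S:ft} There is a bounded $\Delta$ with the following property. If $r\in\Omega$, and $b\in[\pp_rx,\pp_ry]$ is at least $\Delta$ from both ends, then $(k,r)$ is near $L(x,y)$ whenever $\beta(k)\approx b$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{S:slice}) If $\pp_tx$ and $\pp_ty$ are far apart, take $c=b$. Otherwise, by (\ref{eq:proj}), it suffices to find any $c$ with $\sigma_t(c)$ near $[\zeta x,\zeta y]$. The ladders $\LL[p,t]$ and $\LL[t,q]$ are quasiconvex, intersect, and contain $\zeta x$ and $\zeta y$ respectively. So some vertex of $[\zeta x,\zeta y]$ is near both. The retraction to the first ladder sends the second to cells containing $t$, so this vertex is near the image of $\sigma_t$.

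(\ref{S:ft}) The geodesic $\sigma_r([\pp_rx,\pp_ry])$ lies near $[\zeta x,\zeta y]$, and hence near $\LL[p,q]$. Lemma \ref{lem:acyl} gives $(k',t)$ near $(k,r)$, with $t\in[p,q]$ and with $\zeta(k',t)$ near $[\zeta x,\zeta y]$. By (\ref{eq:proj}), $(k',t)$ is near $L(x,y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]
We check the hypotheses of Proposition \ref{prop:guess}.

\emph{Connectedness.} The part of $L(x,y)$ over a single $t$ is coarsely connected, by Lemma \ref{lem:basic}(\ref{B:sec}). Given $t$, choose $c$ as in Lemma \ref{lem:slices}(\ref{S:slice}) and choose $k$ with $\beta(k)=\pp_B(c)$. Every $t'$ sufficiently close to $t$ shares with $t$ a cell of $c$ and a cell of $k\mu$. So $(k,t)$ and $(k,t')$ are adjacent, and by (\ref{eq:proj}) they are near the parts of $L(x,y)$ over $t$ and $t'$. Compactness of $[p,q]$ now shows that $L(x,y)$ is uniformly coarsely connected.

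\emph{Adjacent vertices.} For a cusp edge, $L(x,y)$ lies over one boundary line. For the other edges, each $(g,t)$ with $t\in[p,q]$ is equal or adjacent to $x$ along an edge of the same type. So $\pp_tx\approx\pp_ty\approx\beta(g)$, and $L(x,y)$ is bounded.

\emph{Thin triangles.} Let $(k,t)\in L(x,y)$, put $b=\beta(k)$, and let $v$ be a third vertex lying over $r\in\Omega$. Triangles are thin in $Q_k$, so by symmetry we may assume that $t$ is near some $t'\in[p,r]$ in $Q_k$. Then $(k,t)\approx(k,t')$ in $\cH'$ and $\sigma_t(b)\approx\sigma_{t'}(b)$ in $Z$. Write $b_x,b_y,b_v$ for the images of $x,y,v$ under $\pp_{t'}$. Fix $\Delta_1$ much larger than $\Delta$. If $b$ is within $\Delta_1$ of $[b_x,b_v]$, then $(k,t')$ is near $L(x,v)$ and we are done. Assume it is not.

We claim that the Gromov product $(b_x\cdot b_y)_b$ is bounded independently of $\Delta_1$. Let $b'\in[b,b_x]$ be at this distance from $b$. The geodesics from $\sigma_{t'}(b)$ to $\zeta x$ and to $\zeta y$ both pass near $\sigma_{t'}(b')$. Hence so does the geodesic from $\sigma_{t'}(b)$ to any point of $[\zeta x,\zeta y]$. Take $c$ from Lemma \ref{lem:slices}(\ref{S:slice}) for $t$ and $b$. It follows that $\sigma_t([b,c])$ passes near $\sigma_{t'}(b')$, so $b'$ is near $[b,c]$. But $b'$ is near $B$ and $\pp_B(c)\approx b$. Thus $b'\approx b$, proving the claim.

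Since $(b_x\cdot b_v)_b$ is large, the claim shows that $(b_v\cdot b_y)_b$ is bounded independently of $\Delta_1$. So $b$ is near $[b_v,b_y]$, and $d_Y(b,b_v)>\Delta_1$. This geodesic therefore has a point within $\Delta+C$ of $b$ that is at least $\Delta$ from both of its ends. By Lemma \ref{lem:slices}(\ref{S:ft}), $(k,t')$ is near $L(v,y)$.
\end{proof}

\section{$E_G$ is an HHG}\label{sec:axioms}

For a domain $V$ that is not compatible with a domain $T$, put $\rho^T_V=\hp_V(P_T)$. This set is bounded by Lemma \ref{lem:basic}(\ref{B:rho}). We verify the geometric axioms for domains first, and add containers at the end.

\subsection{Bounded geodesic image and consistency}

\begin{prop}\label{prop:bgi}
Let $V\pnest W$ be domains. If a geodesic of $\cH(W)$ from $\hp_Wx$ to $\hp_Wy$ is far from $\rho^V_W$, then $\hd_V(x,y)$ is bounded.
\end{prop}

\begin{proof}
No domain is properly nested in an annulus or a thin domain. Suppose $W$ is horizontal and $\hd_V(x,y)$ is large. Then $d_V(x,y)$ is large, so $[\pi_Wx,\pi_Wy]$ passes near $\partial V$. Since $\partial\bar V$ is close to $G$, the geodesic between the closest point projections also passes near $\partial V$.

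Now let $W$ be wide, put $Y=\bar W$, and write $\rho=\rho^V_W$. A step of type $T$ lies near $\rho^T_W$. If $V$ is compatible with $T$, this set meets $\rho$ by Lemma \ref{lem:lattice}(\ref{L:meet}). So Lemma \ref{lem:edges} gives:
\begin{equation}\label{eq:local}
\text{edges of $\cH(W)$ that are far from $\rho$ have bounded image under $\hp_V$.}
\end{equation}
In particular we may assume that $x=(g,p)$ and $y=(h,q)$ with $p,q\in\Omega_W$. Then $L(x,y)$ is far from $\rho$. Suppose for a contradiction that $\hd_V(x,y)$ is large. There are three cases.

\medskip
\emph{Case 1: $V=V_\ell$ for a boundary line $\ell$.} Here $Y$ must be active. For $t\in\ell$ we have $\hp_V\approx\pp_t$, by (\ref{eq:zeta}) and Lemma \ref{lem:Z}(\ref{Z:cusp}). By Lemma \ref{lem:slices}(\ref{S:ft}), $L(x,y)$ passes near a vertex over $\ell$, and hence near $\rho$.

\medskip
\emph{Case 2: $V$ is $W_\ell$ or the annulus about $c_\ell$, for a boundary line $\ell$.} The vertices $x$ and $y$ do not meet $H_\ell$, so lines separate $p$ and $q$ from $\ell$. By (\ref{eq:thin}) or Lemma \ref{lem:shadow}, $\theta_\ell(p)$ and $\theta_\ell(q)$ are far apart. By (H3), some $t\in[p,q]$ is separated from $\ell$ by no line. A vertex of $L(x,y)$ over $t$ meets $H_\ell$, so it is near $\rho$.

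\medskip
\emph{Case 3: $\bar V$ has a boundary curve $u$ that is non-peripheral in $Y$.} Let $g_0$ be a gate for $\partial\bar V$. We first find $w_i=(g_i,t_i)\in L(x,y)$, for $i=1,2$, such that
\[\hp_V(w_1)\approx\hp_V(x),\qquad\hp_V(w_2)\approx\hp_V(y),\qquad o_i=(g_0,t_i)\text{ is near }\rho.\]
If $V=W_\ell$, choose $t_1$ and $t_2$ in $[p,q]$ with heights three steps inside those of $p$ and $q$. Then use (\ref{eq:thin}), (H3), and Lemma \ref{lem:walls}.

Otherwise define a convex set $N$ as follows. If $V$ is wide, let $N=\Omega_V$. If $V$ is horizontal, let $N$ be the union of $\Omega_V$ and the cells of $\partial\bar V$ that meet it. These cells come from vertical domains $T$ with $W\not\nest T$ and $P_T\cap P_V\ne\emptyset$. In both cases $(g_0,t)$ is near $\rho$ for all $t\in N$. By Lemma \ref{lem:basic}(\ref{B:half}), applied to $V$ itself or to an adjacent $T$, the map $\hp_V$ is bounded over each closed half-plane complementary to $N$. Hence $[p,q]$ meets $N$ in a nonempty segment $[t_1,t_2]$. Take $w_1=x$ if $t_1=p$, and otherwise any vertex of $L(x,y)$ over $t_1$. Choose $w_2$ in the same way.

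If $Y$ is inactive, then $w_1\approx o_1$, which is a contradiction. So $Y$ is active. The geodesic $[w_1,w_2]$ is far from $\rho$, while $o_1$ and $o_2$ are near $\rho$. By hyperbolicity, the geodesics $[w_i,o_i]$ contain points that are near each other and far from $\rho$. Replacing these geodesics by the sets $L(w_i,o_i)$, we may take these points to be $w_i'=(k_i,t_i)$, with $\beta(k_i)$ near $[\beta(g_i),\beta(g_0)]$.

By Lemma \ref{lem:basic}(\ref{B:sec}) for $W$, the curve $\beta(k_i)$ is far from $\beta(g_0)\approx u$. So all of $[\beta(g_i),\beta(k_i)]$ is far from $u$, and $d_{\bar V}(g_i,k_i)$ is bounded by Theorem \ref{thm:MM}(\ref{M:bgi}). Lemma \ref{lem:basic}(\ref{B:sec}) for $V$ gives $\hp_V(w_i)\approx\hp_V(w_i')$, and (\ref{eq:local}) gives $\hp_V(w_1')\approx\hp_V(w_2')$. Thus $\hd_V(x,y)$ is bounded.
\end{proof}

Use Lemma \ref{lem:edges} to subdivide a geodesic of $\cH(W)$ into steps. We call the result a \emph{refined geodesic}.

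\begin{cor}\label{cor:strong}
Let $V\pnest W$ be domains, with $W$ wide. If $V$ is compatible with none of the types in an initial segment of a refined geodesic, then $\hp_V$ is bounded on that segment.
\end{cor}

\begin{proof}
Each step of the segment has bounded image. Only boundedly many steps are near $\rho^V_W$, and Proposition \ref{prop:bgi} controls the parts before and after them.
\end{proof}

\begin{prop}\label{prop:cons}
If domains $U$ and $V$ overlap, then $\hd_U(x,\rho^V_U)$ or $\hd_V(x,\rho^U_V)$ is bounded, for every $x\in\X$.
\end{prop}

\begin{proof}
If both are horizontal, this follows from Theorem \ref{thm:MM}(\ref{M:beh}), since closest point projections are coarsely Lipschitz. Otherwise $W=U\vee V$ is wide. Take a refined geodesic in $\cH(W)$ from $x$ to a vertex of $P_U$.

The domains $U$ and $V$ are not both compatible with the type $T$ of any step. Indeed, they are not both nested in $T$, because $W\not\nest T$. They are not both orthogonal to $T$, because one of them is vertical. If one were nested in $T$ and the other orthogonal to it, they would be orthogonal.

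If neither is ever compatible with a type, Corollary \ref{cor:strong} gives $\hp_V(x)\approx\rho^U_V$. Otherwise consider the first step whose type $T$ has $U$ or $V$ compatible with it, and suppose by symmetry that it is $U$. Corollary \ref{cor:strong} and the definition of type give $\hp_V(x)\approx\rho^T_V$. This set meets $\rho^U_V$ by Lemma \ref{lem:lattice}(\ref{L:meet}).
\end{proof}

\subsection{Uniqueness}

\begin{lem}\label{lem:labels}
Let $x=(g,p)$ and $y=(h,q)$ satisfy $\hd_V(x,y)\le\kappa$ for all domains $V$. Let $W$ be a wide domain with $p\in\Omega_W$. There is a path in $\cH'$ starting at $x$ whose length, and whose diameter as measured by $d_{\bar W}$ on first coordinates, are bounded in terms of $\kappa$. It ends at $y$ if $q\in\Omega_W$. Otherwise it ends over the boundary line $\ell_q$ with $q\in H_{\ell_q}$.
\end{lem}

\begin{proof}
Take a geodesic in $\cH'$ from $x$ to $(h,q')$, where $q'$ is the point of $\Omega_W$ nearest to $q$. If $q\notin\Omega_W$, stop at the first vertex over $\ell_q$. We may assume that $\bar W$ is active. Only cusp edges can change $\beta$ by a large amount, and there is at most one cusp edge over each boundary line.

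Consider a cusp edge of our path, lying over $\ell$. All other edges of the geodesic, and the move from $(h,q')$ to $y$, have bounded image under $\pi_{V_\ell}$. This follows from (\ref{eq:zeta}) for edges that are not cusp edges, and from Lemma \ref{lem:cusp} for the rest. At the ends of the cusp edge we have $\hp_{V_\ell}\approx\beta$, by (\ref{eq:hor}). So the change in $\beta$ is bounded in terms of $\hd_{V_\ell}(x,y)$ and the length of the geodesic.
\end{proof}

\begin{prop}\label{prop:uniq}
For each $\kappa$, the pairs $x,y$ with $\hd_V(x,y)\le\kappa$ for all domains $V$ are at uniformly bounded distance in $\X$.
\end{prop}

\begin{proof}
Suppose not. By cocompactness there are $x=(1,p)$ and distinct vertices $y_n=(h_n,q_n)$ whose projections are all within $\kappa$ of those of $x$. We pass to subsequences freely. We may also move $x$ a bounded distance, at the cost of increasing $\kappa$. Let $q_n\to\xi\in\HH\cup\partial\HH$.

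\medskip
\emph{Case 1: $\xi\in\HH$.} By Theorem \ref{thm:MM}(\ref{M:cpt}), $d_V(x,y_n)\to\infty$ for some subsurface $V$ of $S^z$. Replace $x$ by $(1,q_n)$ and put $U=\bar V$. Lemma \ref{lem:section} gives $d_U(1,h_n)\to\infty$, so $U$ is active. If $V$ is an annulus, it is a domain with $\hp_V=\pi_V$, a contradiction. Otherwise $U$ is not an annulus. If $q_n$ lies in a lift of $U$, then Lemma \ref{lem:labels} bounds $d_U(1,h_n)$. If not, then $q_n\in\Omega_{V'}$ for a horizontal domain $V'$ over $U$, and (\ref{eq:hor}) bounds $d_U(1,h_n)$. Both are contradictions.

\medskip
From now on, $\xi\in\partial\HH$. For quasiconvex subgroups of $\Gamma$, the intersection of the limit sets is the limit set of the intersection. So there is a smallest vertical domain $W$ with $\xi$ in the limit set of $\Omega_W$.

\medskip
\emph{Case 2: $W=W_\ell$ is thin.} Then $|\theta_\ell(q_n)|\to\infty$, so $\bar\ell$ is active by (\ref{eq:thin}). Take a curve of $h_n\mu$ that crosses $\bar\ell$. Its cell at $q_n$ is the convex hull of its sides, so the heights of the endpoints of these sides are unbounded as $n\to\infty$. By Lemma \ref{lem:shadow}, $y_n$ has unbounded projection to one of the two boundary annuli of $W_\ell$. Both are domains, a contradiction.

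\medskip
\emph{Case 3: $W$ is wide.} Put $Y=\bar W$ and assume $p\in\Omega_W$. By minimality, $\xi$ is not an end of a boundary line. So the paths from Lemma \ref{lem:labels} end over points converging to $\xi$. Their edges of types (b), (c), and (d) give chains of boundedly many convex subsets of $\Omega_W$, with consecutive sets meeting. Pass to Hausdorff limits in the closed disc. The first limit that contains $\xi$ also contains another point, and hence a ray to $\xi$. Let $K_n$ be the sets converging to this limit. They are not boundary lines, since those are locally finite.

If the edge has type (b), with first coordinate $g_n$, let $a_n$ be either curve of $g_n\mu$. If it has type (d), let $a_n\in\A$ be a defining curve for $T$ whose cell contains $\Omega_T$ but not $\Omega_W$. In both cases $a_n$ is close to $G$ and $K_n$ lies in a cell of $a_n$. If $a_n$ cuts $Y$, then $d_Y(a_n,\mu)$ is bounded by Lemma \ref{lem:labels}.

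We claim that, after passing to a subsequence, $\xi$ lies in the limit set of a cell of $a_1$. This gives the desired contradiction. For type (d) it violates the minimality of $W$. For type (b) it holds for both curves of $g_1\mu$, so the stabilizers of their cells have nontrivial intersection, which is impossible for a filling pair. The claim is clear if $a_1$ does not cut $Y$, so assume that all the $a_n$ cut $Y$.

Suppose infinitely many isotopy classes of arcs or curves occur in the sets $a_n\cap Y$. By Theorem \ref{thm:MM}(\ref{M:cpt}), $d_U(a_n,\mu)\to\infty$ for some $U\nest Y$. Then $U$ is active and $U\ne Y$. By minimality of $W$, the ray crosses infinitely many lines of $\partial U$. So for large $n$, the sets $K_n$ all meet the same three consecutive lines. Lemma \ref{lem:cross} then bounds $d_U(a_n,a_{n'})$, which is impossible.

We may therefore assume that the set of isotopy classes in $a_n\cap Y$ is constant. If the claim fails, the ray crosses infinitely many lifts of components of $a_1\cap Y$. Associate to each such lift the convex hull of the two boundary lines on which it ends, or the lift itself if it is a whole line. Since $\xi$ is not an end of a boundary line, these sets shrink to $\xi$, and the ray passes completely through one of them. But every $a_n$ has a lifted component joining the same two boundary lines, or equal to the same line, and $K_n$ cannot cross it. This contradicts the fact that the ray lies in the limit of the $K_n$.
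\end{proof}

\subsection{The remaining axioms}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathfrak S$ consist of the nonempty sets of pairwise orthogonal domains, with a singleton identified with its member. Write $\mathbf V\nest\mathbf W$ if each member of $\mathbf V$ is nested in a member of $\mathbf W$. Write $\mathbf V\perp\mathbf W$ if each member of one is orthogonal to each member of the other. The axiom on relations is then clear.

If $\mathbf V$ has more than one member, let $\cH(\mathbf V)$ be a point. Put $P_{\mathbf T}=\bigcap_{T\in\mathbf T}P_T$, which is nonempty by Lemma \ref{lem:lattice}(\ref{L:meet}), and put $\rho^{\mathbf T}_{\mathbf V}=\hp_{\mathbf V}(P_{\mathbf T})$. If a domain $V$ is neither nested in nor orthogonal to $\mathbf T$, it fails to be compatible with some member of $\mathbf T$. So these sets are bounded where required.

Everything is equivariant. The boundary curves of $\mathbf T$ have bounded intersection with some vertex of $\X$, so $\mathfrak S$ has finitely many $E_G$-orbits. The spaces are uniformly hyperbolic by Section \ref{sec:domains} and Proposition \ref{prop:hyp}. Bounded geodesic image and uniqueness are Propositions \ref{prop:bgi} and \ref{prop:uniq}. Consistency follows from Proposition \ref{prop:cons} and Lemma \ref{lem:lattice}(\ref{L:meet}).

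\medskip
\emph{Containers.} If a nonempty family of domains is closed under joins of overlapping pairs, its maximal members are pairwise orthogonal. They therefore form an element of $\mathfrak S$. By Lemma \ref{lem:lattice}(\ref{L:join}), this applies to the domains nested in $\mathbf W$ and orthogonal to $\mathbf V$, and it gives the container.

\medskip
\emph{Large links.} If $\mathbf W$ has several members, take the members themselves. Let $W$ be wide, and take a refined geodesic from $x$ to $y$. For each type $T$ that occurs, the domains nested in $W$ and compatible with $T$ are closed under joins, and $W$ is not among them. So they are all nested in one element of $\mathfrak S$ properly nested in $W$. By Corollary \ref{cor:strong}, these elements suffice.

Let $W$ be horizontal. If $V\pnest W$ and $\hd_V(x,y)$ is large, then some vertex $v$ of a fixed geodesic $[\pi_Wx,\pi_Wy]$ does not cut $V$. Such a vertex is near $\pi_{\bar W}(G)$, and the geodesic has at most $C\hd_W(x,y)+C$ vertices with this property. For each one, use the maximal domains nested in $W$ and not cut by $v$.

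\medskip
\emph{Partial realization.} It suffices to treat pairwise orthogonal domains $V_j$ other than $S^z$, and to realize the points $p_j$ by a vertex of $\bigcap_jP_{V_j}$. At most one $V_j$ is vertical; call it $W$. Choose $t\in\bigcap_j\Omega_{V_j}$. If $W$ is wide, we choose $t$ more carefully. In each $Q_g$, every point of $\Omega_W$ is near a boundary line, because $\Gamma$ acts on $Q_g$ with a quotient of fixed finite size. So the prescribed point of $\cH(W)$ is near the vertices meeting some $H_\ell$, and we take $t\in\ell$.

By Lemma \ref{lem:hqc}(\ref{G:gate}), there is a gate $g$ for $\bigcup_j\partial\bar V_j$ that has the prescribed projection to $\bar V_j$ for every non-annular horizontal $V_j$. By (\ref{eq:hor}) and (E3), the vertex $(g,t)$ has the correct coordinates in these domains, and in $W$ if $W$ is wide.

For each annular $V_j$, a bounded power of the twist about $V_j$ lies in $E_G$, by Lemma \ref{lem:hqc}(\ref{G:supp}). We use powers of it to correct the coordinate in $V_j$. These twists preserve every $P_{V_i}$ and fix the boundary lines of $W$. They therefore move the coordinates already arranged by a bounded amount. Finally, suppose $W=W_\ell$ with $\bar\ell$ inactive. Correct its coordinate by an element of $\Gamma_W$. This is a multitwist about $\partial W$, and the curves of $\partial W$ are not cores of any $V_j$, so the other coordinates move by a bounded amount.
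\end{proof}

\section{Geometrically finite subgroups}\label{sec:apps}

\subsection{Reducibly geometrically finite groups}

\begin{proof}[Proof of Theorem \ref{thm:rgf}]
Call a subsurface $U$ \emph{active for} a peripheral coset $P$ if $\pi_U(P)$ is unbounded. Such a $U$ is proper, and Lemma \ref{lem:hqc} applies to each coset after translation.

We first show that subsurfaces $U,U'$ that are active for distinct cosets $P,P'$ must overlap. Otherwise we may assume $U'\nest U$ or $U'\perp U$. By Lemma \ref{lem:hqc}(\ref{G:supp}), the stabilizer of $\partial U$ in $G$ then contains infinite subgroups of the stabilizers of both $P$ and $P'$. It has bounded orbits in $\C(S)$, and hence in the coned-off Cayley graph, so it is parabolic. This contradicts almost malnormality of the peripheral subgroups.

By \cite[Proposition 5.7]{RST}, a subset is hierarchically quasiconvex if hierarchy paths with ends in it stay near it, with a bound depending on their constants. So let $\phi$ be between $g,h\in G$; we show that $\phi$ is near $G$. Let $g=x_0,\dots,x_n=h$ be the group elements on a geodesic in the coned-off Cayley graph. The $j$th step is either a generator or lies in a coset $P_j$, and these cosets are distinct.

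The sequence $x_j$ is a quasigeodesic in $\C(S)$. For $U\ne S$, only boundedly many steps are near $\partial U$, and Theorem \ref{thm:MM}(\ref{M:bgi}) controls the rest. So if $U$ is active for no $P_j$, then $\pi_U(x_i)$ is coarsely constant. If $U$ is active for $P_j$, then $\pi_U(x_i)\approx\pi_U(g)$ for $i<j$, and $\pi_U(x_i)\approx\pi_U(h)$ for $i\geq j$.

Say that step $j$ is \emph{started} if $d_U(\phi,g)$ is large for some $U$ active for $P_j$. Say that it is \emph{unfinished} if $d_U(\phi,h)$ is large for some such $U$. Let $i<j$, and let $U_i$ and $U_j$ be active for $P_i$ and $P_j$. Then
\[\pi_{U_j}(\partial U_i)\approx\pi_{U_j}(P_i)\approx\pi_{U_j}(g)\quad\text{and}\quad\pi_{U_i}(\partial U_j)\approx\pi_{U_i}(P_j)\approx\pi_{U_i}(h).\]
By Theorem \ref{thm:MM}(\ref{M:beh}), no unfinished step precedes a started one.

Choose $k$ with $\pi_S(\phi)\approx\pi_S(x_k)$. By Theorem \ref{thm:MM}(\ref{M:bgi}), no step far before $k$ is unfinished and no step far after $k$ is started. Hence there is $j$ near $k$ such that no step before $j$ is unfinished and no step after $j$ is started. For $U$ active for $P_j$, the projection $\pi_U(\phi)$ is near $\pi_U(P_j)$. For every other $U$, it is near $\pi_U(x_j)$. So $\phi$ is near $P_j$ if the step is peripheral, and near $x_j$ otherwise.

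Multicurve stabilizers and groups generated by powers of twists about disjoint curves are hierarchically quasiconvex, by the product structure in Theorem \ref{thm:MM}(\ref{M:prod}). This gives the last statement.
\end{proof}

\subsection{Extensions that are not hierarchically hyperbolic}

The obstruction is that a plane in an HHG has only two coordinate directions. Arguments of this kind go back to the cubical flat torus theorem of Wise and Woodhouse \cite{WW}. The first step below is a special case of the hierarchical quasiconvexity of highest abelian subgroups, due to Azuelos and Hagen \cite{AH}; we include a direct argument.

Let $B\cong\ZZ^k$ be a subgroup of an HHG, and let $\Bg(B)$ be the set of domains to which it has unbounded projection. By \cite[Proposition 2.17]{HRSS}, $\Bg(B)$ is a finite set of at least $k$ pairwise orthogonal domains. The projection of $B$ to each of them is a quasi-line, its other projections are uniformly bounded, and its hierarchically quasiconvex hull is quasi-isometric to $\ZZ^{|\Bg(B)|}$.

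A finite index subgroup $B_0$ fixes each $U\in\Bg(B)$ and the ends of its quasi-line. Translation along the quasi-line gives a homomorphism $\tau_U\colon B_0\to\mathbb R$. For $B'\le B$, we have $U\in\Bg(B')$ exactly when $\tau_U$ is nonzero on $B'\cap B_0$. By the distance formula, the $\tau_U$ together embed $B_0$ as a discrete subgroup, and $B$ is undistorted.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Suppose $E_G$ is an HHG. For a cell $R$ of $c_1\cup c_2\cup c_3$, take $t$ in its interior and lift $A$ to a subgroup $A_R<E_G$, using the twists about the curves $\sigma_t(c_i)$. This subgroup commutes with the stabilizer $\Gamma_R$ of $R$ in $\Gamma$, which is free and nonabelian. For $1\ne f\in\Gamma_R$, put $B_f=A_R\times\langle f\rangle\cong\ZZ^3$.

\medskip
\emph{Step 1: $|\Bg(B_f)|=3$.} Let $F$ be the set of elements whose projections are all within a given distance of those of $B_f$. Fix a basis of the finite index subgroup $B_0<B_f$. Each basis element $b$ moves every projection of every $x\in F$ by a uniformly bounded amount. By uniqueness, $x^{-1}bx$ takes finitely many values. So $F$ lies in finitely many right cosets of the centralizer of $B_0$.

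This centralizer meets $\Gamma$ in a cyclic group, and by hypothesis its image in $G$ is commensurable with $A$. So it contains $B_0$ with finite index, and $F$ lies in a finite neighborhood of $B_f$. In particular the hull of $B_f$ is quasi-isometric to $\ZZ^3$.

\medskip
\emph{Step 2: $|\Bg(A_R)|=2$.} Otherwise $\Bg(A_R)=\Bg(B_f)$ for every $f$, and each quasi-line of $B_f$ is at finite Hausdorff distance from the corresponding quasi-line of $A_R$. Take $f,f'\in\Gamma_R$ that do not commute. All projections of $B_{f'}$ are then uniformly near those of $B_f$. By Step 1, $B_{f'}$ lies in a finite neighborhood of $B_f$. So a power of $f'$ lies in $B_f$, which is impossible.

\medskip
\emph{Step 3.} Let $R$ be a lift of the pair of pants. For each $i$, let $R_i$ be the cell adjacent to $R$ across a line of $c_i$, and let $\gamma_i$ generate the stabilizer of that line. Passing from $R$ to $R_i$ changes only the lift of $\mathsf T_{c_i}$, and multiplies it by $\gamma_i^{\pm1}$. So $A_R$ and $A_{R_i}$ generate $B_{\gamma_i}$, and both contain the cyclic group $K_i<A_R$ defined by $n_i=0$.

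The two-element sets $\Bg(A_R)$ and $\Bg(A_{R_i})$ have union $\Bg(B_{\gamma_i})$, which has three elements. So some $U_i\in\Bg(A_R)$ does not lie in $\Bg(A_{R_i})$, and $\tau_{U_i}$ vanishes on a finite index subgroup of $K_i$. Two of the three domains $U_i$ coincide. The corresponding groups $K_i$ generate a finite index subgroup of $A_R$, so $A_R$ has bounded projection to this domain. This contradicts $U_i\in\Bg(A_R)$.

Finally, if $A$ is a peripheral subgroup of a relatively hyperbolic group $G$, the hypothesis on centralizers follows from almost malnormality.
\end{proof}

\end{document}
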